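\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wulff}{\mathcal W}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ic}{\mathcal I}
\newcommand{\ex}{\operatorname{ex}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Disorder destroys the facets of the cubic crystal]{Weak disorder destroys the facets of the cubic crystal in three-dimensional first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
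We consider surfaces of least area in a randomly weighted cubic lattice, and show that tilting a horizontal surface costs nothing to first order. More precisely, we give the edges of $\Z^3$ independent capacities whose density is bounded below on a compact interval of $(0,\infty)$, and prove that the surface tension, also known as the flow constant, is differentiable in the coordinate directions. In particular, the six facets of the Wulff crystal for constant capacities disappear under arbitrarily weak disorder. The proof shows that a facet would produce a shift-invariant measure on non-crossing minimal surfaces, and that no such measure exists.
\end{abstract}

\maketitle

\section{Introduction}

In Euclidean space, the region of given volume and least surface area is a ball. On the cubic lattice it is a cube. A horizontal lattice surface can only be tilted by introducing steps, and each step has a fixed price per unit length. The area therefore has a corner as a function of the direction, and this corner is dual to a flat face of the crystal. These facets are stable under thermal noise: at low temperature the horizontal interface of the Ising model is rigid~\cite{Dob}, and the crystal keeps its facets~\cite{BEF,MS}. It is natural to ask whether they are also stable under a random perturbation of the area.

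The argument of Imry and Ma~\cite{IM} suggests that three is the critical dimension for this question. In $d$ dimensions, raising a patch of side $R$ by one layer costs $R^{d-2}$ along its rim, and changes its random weight by about $R^{(d-1)/2}$. The two are of the same order when $d=3$. Huse and Henley~\cite{HH} predicted that in this case the disorder wins, however weak it is. Surfaces should then be rough, and the facets should be gone.

This paper proves the second half of that prediction. It is a question about the regularity of a limit shape, and such questions have been much harder than those about the delocalization of individual minimizers. In the plane, where minimal surfaces are geodesics, delocalization was proved by Ahlberg and Hoffman~\cite{AH} in 2016. Differentiability of the limit shape was obtained only in 2026, for Gamma weights~\cite{OAI}, and then for last-passage percolation~\cite{JRS}. To our knowledge, differentiability of the surface tension in three dimensions has not been established for any non-degenerate distribution.

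Our strategy comes from the work of Ahlberg, Hanson and Hoffman~\cite{AHH} on the highways and byways problem. They show that a failure of their theorem would produce, by averaging over translations and taking a weak limit, a shift-invariant measure on non-crossing geodesics of a kind that cannot exist. We follow the same plan with surfaces in place of geodesics.

\subsection{Model description and result}

We use the higher-dimensional version of first-passage percolation introduced by Kesten~\cite{Kes}. Write $e=(x,i)$ for the edge of $\Z^3$ between $x$ and $x+\be_i$, and give it a {\bf capacity} $\omega_e=\omega_i(x)$. The capacities are independent, with a common density that is supported on an interval $[\omega_-,\omega_+]\subset(0,\infty)$ and bounded away from zero there. The uniform distribution on $[1,1+\eps]$ is an example. For $u:\Z^3\to\R$ we write
$$
\nabla_eu=\nabla_iu(x):=u(x+\be_i)-u(x)\quad\text{and}\quad\omega\cdot|\nabla u|(x):=\sum_{i=1}^3\omega_i(x)|\nabla_iu(x)|.
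$$

A {\bf configuration} is a function $\sigma:\Z^3\to\{0,1\}$. Its {\bf cut edges} are those with $\nabla_e\sigma\neq0$, and the plaquettes dual to them form a surface. Let $\Lambda_N:=\{1,\ldots,N\}^2$, and let $H_N(\sigma)$ be the total capacity of the cut edges with an endpoint in the cylinder $\Lambda_N\times\Z$. For $\nu\in\R^3$ with $\nu_3>0$, let $M_N(\nu)$ be the minimum of $H_N$ over configurations that differ from $\one\{\nu\cdot x>0\}$ only at finitely many sites, all in the cylinder. The {\bf surface tension}, or {\bf flow constant}, is
\begin{equation}\label{eq:tau}
\tau(\nu):=\nu_3\lim_{N\to\infty}N^{-2}\,\E[M_N(\nu)].
\end{equation}
It is standard that the limit exists, and that $\tau$ extends to a norm on $\R^3$ with the symmetries of the lattice; see~\cite{Kes,RT}. It is also the zero-temperature surface tension of the Ising ferromagnet with couplings $\omega_e/2$.

\begin{theorem}\label{thm:main}
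For first-passage percolation on $\Z^3$ with capacities as above, $\tau$ is differentiable at $\be_3$. That is,
$$
\tau(\theta_1,\theta_2,1)=\tau(\be_3)+o(|\theta|)\quad\text{as }\theta\to0.
$$
\end{theorem}

The theorem says that steps on a horizontal surface have zero energy per unit length. It gives no rate, and we do not treat other directions or positive temperature.

\subsection{The surface tension and the Wulff crystal}

The {\bf Wulff crystal} is the unit ball of the dual norm,
$$
\Wulff:=\{p\in\R^3:p\cdot\nu\le\tau(\nu)\text{ for all }\nu\in\R^3\}.
$$
It minimizes surface energy at fixed volume; see~\cite{Wou} for the Wulff construction in random media. When all capacities equal one, $\tau$ is the $\ell^1$-norm and $\Wulff=[-1,1]^3$.

Set $\tau_0:=\tau(\be_3)$. The subdifferential of $\tau$ at $\be_3$ is the face $\Wulff\cap\{p_3=\tau_0\}$, which contains $\tau_0\be_3$ by symmetry. Theorem~\ref{thm:main} thus has the following geometric form.

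\begin{cor}
Each of the six planes $\{p_i=\pm\tau_0\}$ meets $\Wulff$ in a single point. In particular, the crystal has no facet orthogonal to a coordinate axis.
\end{cor}

\subsection{Outline of the proof}

Suppose that there is a facet. By duality there are then two stationary flows which both carry the maximal vertical flux, but which drift horizontally in opposite directions. A nearly minimal surface is nearly saturated by both, so it is nearly tangent to their difference. From this we shall build a shift-invariant measure on non-crossing minimal surfaces, each of which stays at a tight distance from a horizontal plane. Theorem~\ref{thm:non-crossing} shows that there is no such measure.

We work with stationary families of non-crossing surfaces, and keep track of their excess energy $D$ and their typical distance $T$ from a plane. The aim is to send $D$ to zero while $T$ stays bounded. There are three steps.
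\begin{itemize}
\item A multi-scale concentration argument gives families with arbitrarily small $D$ and with $\log T$ at most of order $(\log1/D)^{3/4}$.
\item Since the surfaces follow the flow lines, information about their height is carried unchanged over horizontal distances up to $T/D$. Independent slabs contribute orthogonal pieces of information, so a slab much thinner than $T/D$ contributes almost none. Replacing the family in each slab by a conditional quantile then halves $T$.
\item The halving fails on a small fraction of space, and these failures would accumulate under iteration. We avoid this by minimizing a potential that involves $D$ and five quantiles of the height. The first step forces near-minimizers to have small $D$, and together with the second it forces them to have bounded $T$.
\end{itemize}

\subsection{Outline of the paper}

Section~\ref{sec:background} reviews earlier work, introduces flows and records the standard estimates that we use. Section~\ref{sec:ergodic} treats shift-invariant families of surfaces and proves that none of them is exactly minimal. Section~\ref{sec:facet} carries out the three steps above and proves Theorem~\ref{thm:main}.

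\section{Minimal surfaces in first-passage percolation}\label{sec:background}

\subsection{Localization and delocalization}

Aizenman and Wehr~\cite{AW} made the Imry--Ma argument rigorous for two-dimensional spin systems. Bovier and K\"ulske~\cite{BK} used their method to rule out covariant Gibbs states for disordered solid-on-solid surfaces in three dimensions. These are the closest precursors of Theorem~\ref{thm:non-crossing}. In the other direction, Bassan, Gilboa and Peled~\cite{BGP} proved that horizontal minimal surfaces are localized in dimensions $d\ge4$ when the disorder is weak, so Theorem~\ref{thm:main} is not expected to hold there. Dembin and Garban~\cite{DG} studied the fluctuations of the minimal capacity. None of these works shows that a facet implies localization, and this implication is our main task.

\subsection{Flows}

Flows will play the part that Busemann functions play in the plane. In periodic media they are known as calibrations, and Chambolle, Goldman and Novaga~\cite{CGN} used them to relate differentiability of the surface tension to the structure of plane-like minimizers.

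\begin{definition}
A {\bf flow} is a measurable and translation-covariant function $f=(f_i(x))$ of $\omega$ such that, almost surely, $|f_e|\le\omega_e$ for all $e$ and $\sum_i(f_i(x)-f_i(x-\be_i))=0$ for all $x$. Its {\bf mean} is $\E[f(0)]\in\R^3$.
\end{definition}

Write $f\cdot\nabla w:=\sum_if_i\nabla_iw$. If $f$ is a flow or a constant vector, then summation by parts gives
\begin{equation}\label{eq:parts}
\sum_x\chi(x)\,f\cdot\nabla w(x)=-\sum_xw(x)\sum_if_i(x-\be_i)\nabla_i\chi(x-\be_i)
\end{equation}
whenever $\chi$ is bounded and $w$ is summable within distance one of the support of $\chi$. The next lemma is a form of max-flow min-cut duality, and we include its short proof.

\begin{lemma}\label{lem:flow}
Every $p\in\Wulff$ is the mean of a flow.
\end{lemma}

\begin{proof}
For $X\in L^1(\P;\R^3)$ let $\|X\|_\omega:=\sum_i\E[\omega_i(0)|X_i|]$. We claim that
\begin{equation}\label{eq:cell}
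\tau(\nu)\le\|\nu+\nabla\phi(0)\|_\omega
\end{equation}
for every $\nu$ and every bounded covariant function $\phi=(\phi(x))$ of $\omega$. By symmetry and continuity we may take $\nu_3>0$. Let $u(x):=\nu\cdot x+\phi(x)\one\{x\in\Lambda_N\times\Z\}$. For $t\in[0,\nu_3)$, the configuration $\one\{u>t\}$ agrees with $\one\{\nu\cdot x>0\}$ off the cylinder, except for at most one site per column. Hence $M_N(\nu)\le H_N(\one\{u>t\})+O(N)$.

Now integrate over $t$. An edge contributes its capacity times the length of the part of $[0,\nu_3)$ that lies between the values of $u$ at its endpoints. In distribution, raising the edge by one unit adds $\nu_3$ to both values. The vertical translates of $e$ therefore contribute $\E[\omega_e|\nabla_eu|]$ in total, and
$$
\nu_3\E[M_N(\nu)]\le N^2\|\nu+\nabla\phi(0)\|_\omega+O(N).
$$
This proves~\eqref{eq:cell}.

By~\eqref{eq:cell}, the linear functional $X\mapsto p\cdot\E[X]$ is dominated by $\|\cdot\|_\omega$ on the subspace of variables $\nu+\nabla\phi(0)$. The Hahn--Banach theorem extends it to a functional $X\mapsto\E[f(0)\cdot X]$ with $|f_i(0)|\le\omega_i(0)$. Then $\E[f(0)]=p$, and $\E[f(0)\cdot\nabla\phi(0)]=0$ for all $\phi$. The latter says that the covariant extension of $f(0)$ has zero divergence.
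\end{proof}

We shall call translations by $\Z\be_2+\Z\be_3$ {\bf transversal}. A flow can be replaced by its mean when it is tested against a slowly varying function.

\begin{lemma}\label{lem:average}
Let $f$ be a flow with mean $p$, and let $A>0$. There is a function $\eps(T)$, tending to zero as $T\to\infty$, with the following property. If $(\omega,w)$ is stationary under transversal translations, $|w|\le T$ and $\E|\nabla_2w(x)|+\E|\nabla_3w(x)|\le A$, then
$$
\big|\E[f_1(x-\be_1)w(x)]-p_1\E[w(x)]\big|\le\eps(T)T.
$$
\end{lemma}

\begin{proof}
Replacing $w(x)$ by its average over a transversal $M\times M$ square changes $\E[f_1(x-\be_1)w(x)]$ by at most $\omega_+AM$. By stationarity the average can then be moved onto $f_1$. The averages of $f_1$ converge to $p_1$ in $L^1$ as $M\to\infty$, since transversal translations act ergodically on $\omega$. Take $M=\lceil\sqrt T\rceil$.
\end{proof}

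\subsection{Three standard facts}

Let $B_r:=[-r,r]^3\cap\Z^3$.
\begin{itemize}
\item[\bf F1] If a configuration has $k$ cut edges inside $B_r$, then one of its two values is taken at no more than $Crk$ sites of $B_r$. This is the $L^1$ Poincar\'e inequality.
\item[\bf F2] If $\{\sigma=0\}$ and $\{\sigma=1\}$ are both connected, then any two cut edges are joined by a chain of cut edges in which consecutive ones lie on a common unit square~\cite{Tim}.
\item[\bf F3] Mark the sites of $\Z^3$ independently with probability $q$. The maximal number of marked sites in a connected set of at most $n$ sites containing the origin has mean at most $Cq^{1/3}n$~\cite{Mar}.
\end{itemize}

\subsection{Model assumptions}\label{sec:assumptions}

Our assumption on the capacities is the one made in~\cite{DEP}. It allows us to write $\omega_e=F(\xi_e)$, where the $\xi_e$ are independent standard Gaussian variables and $F:\R\to[\omega_-,\omega_+]$ is Lipschitz and strictly increasing. Moreover $F'(\xi_e)>0$ almost surely, because $F$ maps $\{F'=0\}$ to a Lebesgue null set. By Gaussian concentration, a function $Y$ of finitely many capacities which is $\lambda$-Lipschitz in the Euclidean norm satisfies
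\begin{equation}\label{eq:conc}
\P(Y\le\E[Y]-t)\le\exp(-ct^2/\lambda^2).
\end{equation}
Here and below, $c$ and $C$ are positive constants that depend only on the distribution of the capacities, and may change from line to line.

\section{An ergodic theory for minimal surfaces}\label{sec:ergodic}

\subsection{Families of surfaces}

The level sets of a function are nested, so their boundaries do not cross. We use this to encode non-crossing surfaces.

\begin{definition}
A {\bf family} is a random function $u(x)=x_3+\phi(x)$, with $\phi:\Z^3\to\R$, such that $(\omega,\phi)$ is stationary under all translations and $\E|\nabla\phi(0)|<\infty$. It may depend on more randomness than $\omega$. Its {\bf excess} is
$$
D(u):=\E\big[\omega\cdot|\nabla u|(0)\big]-\tau_0.
$$
\end{definition}

We do not require $\phi$ itself to be integrable. If $f$ is a flow or a constant vector, then
\begin{equation}\label{eq:null}
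\E[f\cdot\nabla\phi(0)]=0.
\end{equation}
For bounded $\phi$ this follows from stationarity and zero divergence, and in general by truncation and dominated convergence. Define the {\bf deficit} of $u$ with respect to $f$ by
$$
d_e(u,f):=\omega_e|\nabla_eu|-f_e\nabla_eu\ge0.
$$
If the mean of $f$ has third coordinate $\tau_0$, then~\eqref{eq:null} gives
\begin{equation}\label{eq:deficit}
\sum_{i=1}^3\E\big[d_{(x,i)}(u,f)\big]=D(u)\quad\text{for every }x.
\end{equation}
Such a flow exists by Lemma~\ref{lem:flow}, so $D(u)\ge0$. If $D(u)=0$, then $f$ saturates every cut edge of every configuration $\one\{u>t\}$, and by~\eqref{eq:parts} no finite modification lowers its capacity. We therefore call the law of a family with zero excess a {\bf shift-invariant measure on non-crossing minimal surfaces}. Note that the definition includes localization, since $\phi$ is stationary.

\subsection{Weak convergence of families}

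Geodesic measures were introduced by Damron and Hanson~\cite{DH}. We need the analogous limit for surfaces, together with an observation from~\cite[Section~3.4]{AHH}.

\begin{lemma}\label{lem:indep}
Let $(\omega,\phi)$ be stationary, with $\phi$ taking values in $[-\infty,\infty]$. The sigma algebra $\Ic$ of events invariant under horizontal translations is independent of $\omega$.
\end{lemma}

\begin{proof}
Let $A\in\Ic$ and let $B$ depend only on $\omega$. Then $\P(A\cap B)$ is unchanged if $B$ is translated horizontally. Averaging over translations, and using that they act ergodically on $\omega$, gives $\P(A\cap B)=\P(A)\P(B)$.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that there are $T<\infty$ and families $u_n=x_3+\phi_n$ such that $D(u_n)\to0$ and $\P(|\phi_n(0)|\le T)\ge1/2$. Then there is a family with zero excess.
\end{lemma}

\begin{proof}
Let $f$ be a flow with mean $\tau_0\be_3$. Regard $\phi_n$ as taking values in $[-\infty,\infty]$, and take a subsequential weak limit $(\omega,f,\phi)$ of $(\omega,f,\phi_n)$. The limit is stationary, and the law of $(\omega,f)$ is unchanged.

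Since $\omega_e\ge\omega_-$, the quantities $\E|\nabla\phi_n(0)|$ are bounded. Hence $\phi$ is almost surely finite everywhere or finite nowhere. The former event is invariant and has probability at least $1/2$. By Lemma~\ref{lem:indep}, conditioning on it does not change the law of $\omega$. After conditioning, $u=x_3+\phi$ has an integrable gradient by Fatou's lemma, so it is a family. By~\eqref{eq:deficit} the deficits of $u_n$ tend to zero in probability. Thus those of $u$ vanish, and $D(u)=0$.
\end{proof}

\subsection{Measures on non-crossing minimal surfaces}

The following theorem takes the place of the bound on coalescence classes from~\cite{AH,AHH}. Its proof rests on the idea of Aizenman and Wehr~\cite{AW} that a Gaussian fluctuation cannot be bounded by a boundary term of the same order. We do not know how a family responds to a change in the capacities. We therefore keep the family fixed, and change the flow instead.

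\begin{theorem}\label{thm:non-crossing}
There is no shift-invariant measure on non-crossing minimal surfaces in $\Z^3$. That is, every family has $D(u)>0$.
\end{theorem}

\begin{proof}
Suppose that $D(u)=0$, and let $f$ be a flow with mean $\tau_0\be_3$. Then $f_e\nabla_eu=\omega_e|\nabla_eu|$ for all $e$. We write sites as $(y,z)\in\Z^2\times\Z$.

\emph{A perturbation that preserves the law.} Fix $M\ge1$ and let $R$ be large. Divide the vertical edges of each horizontal layer into $R\times R$ blocks, along the grid $R\Z^2$. For a block $B$, the variable $X_B:=R^{-1}\sum_{e\in B}\xi_e$ is standard Gaussian. Let $G_B$ be standard Gaussian variables conditioned to lie in $[-M,M]$, independent of each other and of $(\omega,\phi)$. Set
$$
\Delta_B:=(G_B-X_B)\one\{|X_B|\le M\}\quad\text{and}\quad\tilde\omega_e:=F(\xi_e+\Delta_B/R)\quad\text{for }e\in B,
$$
and let $\tilde\omega_e:=\omega_e$ on horizontal edges. Then $\tilde\omega$ has the law of $\omega$, and $(\omega,\tilde\omega,\phi)$ is stationary under $R\Z^2\times\Z$.

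Write $\Delta_z$ for the variable of the block at height $z$ above $Q:=[0,R)^2\cap\Z^2$. The $\Delta_z$ are independent and have mean zero. Their common law has support $[-2M,2M]$ and does not depend on $R$. By Lemma~\ref{lem:indep} they are independent of $\Ic$.

Let $(Y(y))_{y\in\Z^2}$ be an integrable function of $(\omega,\phi)$ that is covariant under horizontal translations, and let $\kappa:\R^2\to[0,1]$ be Lipschitz. The difference $R(\tilde\omega_e-\omega_e)-\Delta_BF'(\xi_e)$ is dominated by a function of $\xi_e$ which is at most $CM$ and tends to zero almost surely. Hence the mean ergodic theorem gives, as $R\to\infty$,
\begin{equation}\label{eq:linear}
\frac1R\sum_{y\in Q}\kappa(y/R)Y(y)(\tilde\omega_3-\omega_3)(y,z)-\Delta_z\,\E\big[F'(\xi_3(0,z))Y(0)\,\big|\,\Ic\big]\int_{[0,1]^2}\kappa\;\to\;0\quad\text{in }L^1.
\end{equation}
Both terms have $L^1$-norm at most $CM\,\E|Y(0)|$.

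\emph{The family is almost minimal for the new capacities.} Let $\tilde f:=f(\tilde\omega)$ and $\tilde d_e:=\tilde\omega_e|\nabla_eu|-\tilde f_e\nabla_eu\ge0$. The identity~\eqref{eq:null} holds for $\tilde f$ after summing over the fundamental domain $Q\times\{0\}$. Therefore
\begin{equation}\label{eq:smalldef}
\frac1R\sum_{y\in Q}\sum_i\E\big[\tilde d_{((y,0),i)}\big]=\frac1R\sum_{y\in Q}\E\big[(\tilde\omega_3-\omega_3)|\nabla_3u|(y,0)\big]\to0,
\end{equation}
by~\eqref{eq:linear} and since $\Delta_0$ has mean zero and is independent of $\Ic$.

\emph{A boundary estimate.} Let $Z:\R\to\R$ be $1$-Lipschitz with compact support, and set $w:=Z(u)$. Let $\zeta_e:=\nabla_ew/\nabla_eu$, with $0/0:=0$. The sums $\sum_k|Z(t+k)|$ and $\sum_k|Z(t+k)-Z(t'+k)|/|t-t'|$ over $k\in\Z$ are bounded by a constant $C_Z$. Vertical stationarity thus gives
\begin{equation}\label{eq:columns}
\E\sum_z|w(y,z)|\le C_Z,\qquad\E\sum_{e'}|\zeta_{e'}\nabla_{e'}u|\le C_Z\E|\nabla_eu|,\qquad\E\sum_{e'}|\zeta_{e'}|\tilde d_{e'}\le C_Z\E[\tilde d_e],
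\end{equation}
where $e'$ runs over the vertical translates of $e$.

Fix a non-zero $\kappa$ supported in $[1/4,3/4]^2$, and let $\chi(y,z):=\kappa(y/R)$. By~\eqref{eq:parts},
\begin{equation}\label{eq:boundary}
\frac1R\Big|\sum_x\chi(x)(\tilde f-f)\cdot\nabla w(x)\Big|\le\frac C{R^2}\sum_{y\in Q}\sum_z|w(y,z)|.
\end{equation}
The right-hand side converges in $L^1$ to an $\Ic$-measurable variable $\Theta$, which does not depend on $M$. On the left we have, edge by edge,
$$
(\tilde f_e-f_e)\nabla_ew=\zeta_e(\tilde\omega_e-\omega_e)|\nabla_eu|-\zeta_e\tilde d_e.
$$
The contribution of the last term tends to zero in $L^1$, by~\eqref{eq:smalldef} and~\eqref{eq:columns}. To the first term we apply~\eqref{eq:linear} in each layer, and sum over the layers using~\eqref{eq:columns}. With $e(z):=((0,z),3)$ and
$$
a_z:=\E\big[F'(\xi_{e(z)})\,\zeta_{e(z)}|\nabla_{e(z)}u|\,\big|\,\Ic\big]\int\kappa,
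$$
we find that $\E\big[(|\sum_z\Delta_za_z|-\Theta)_+\big]\to0$. This expectation does not depend on $R$. Hence $|\sum_z\Delta_za_z|\le\Theta$ almost surely.

Given $\Ic$ and the other $\Delta_z$, the variable $\Delta_0$ still has support $[-2M,2M]$. It follows that $2M|a_0|\le\Theta$. As $M$ is arbitrary, $a_0=0$ almost surely.

Finally, choose $Z$ with $Z(t)=t$ on $[-k,k]$ and let $k\to\infty$. Dominated convergence gives $\E[F'(\xi_3(0))|\nabla_3u(0)|]=0$, so $\nabla_3u(0)=0$ almost surely. But $\E[\nabla_3u(0)]=1$ by~\eqref{eq:null}, which is a contradiction.
\end{proof}

\section{The facet problem}\label{sec:facet}

Throughout this section we assume, towards a contradiction, that $\tau$ is not differentiable at $\be_3$. The face $\Wulff\cap\{p_3=\tau_0\}$ is then convex, has the symmetries of the square, and is not a single point. Hence there is $s>0$ such that
\begin{equation}\label{eq:assumption}
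P:=\{0,\ \tau_0\be_3\pm s\be_1,\ \tau_0\be_3\pm s\be_2\}\subseteq\Wulff.
\end{equation}
By Lemma~\ref{lem:flow}, each element of $P$ is the mean of a flow.

\subsection{A first bound on the height}

The goal of this subsection is the following statement.

\begin{prop}\label{prop:first}
Assume~\eqref{eq:assumption}. For all large $n$ there is a family with $D(u)\le e^{-n}$ and $\E|\phi(0)|\le\exp(2n^{3/4})$.
\end{prop}

The proof combines concentration with coarse-graining, in the spirit of Alexander~\cite{Ale}, and an improvement of flatness in the spirit of De Giorgi; see~\cite{Giu}. We first set up notation.

Write $|w|_B:=\sum_{x\in B}|w(x)|$. For an integer $r\ge1$ let
$$
\chi_r(x):=r^{-6}\prod_{i=1}^3(r-|x_i|)_+\quad\text{and}\quad\langle h\rangle_{x,r}:=\sum_y\chi_r(y-x)h(y).
$$
The kernel $\chi_r$ has total mass one, is at most $r^{-3}$, and has increments at most $r^{-4}$. With $C_0:=3\omega_+$, identity~\eqref{eq:parts} gives
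\begin{equation}\label{eq:kernel}
|\langle f\cdot\nabla w\rangle_{x,r}|\le C_0r^{-4}|w|_{x+B_r}
\end{equation}
for every flow $f$, and for every constant vector with entries bounded by $\omega_+$. For $v\in\R^3$ set
$$
\Gamma(v):=\max_{p\in P}p\cdot v-\tau_0v_3=\max\big(s|v_1|,\,s|v_2|,\,-\tau_0v_3\big).
$$
This function is convex and vanishes exactly on the upward ray.

Let $\sigma$ be a minimizer for $M_N(\be_3)$. Neither $\{\sigma=0\}$ nor $\{\sigma=1\}$ has a finite component, so {\bf F2} applies. Comparison with a plane shows that $\sigma$ has at most $CN^2$ cut edges meeting the cylinder. Call a configuration {\bf flat} if it equals $\one\{x_3>k\}$ for some $k\in\Z\cup\{\pm\infty\}$, and let $\delta_r(x)$ be the minimum of $|\sigma-V|_{x+B_r}$ over flat $V$. We measure the flatness and the tilt of $\sigma$ at scale $r$ by
$$
\beta(r):=\limsup_{N\to\infty}\frac1{N^2r^3}\E\sum_x\delta_r(x)\quad\text{and}\quad\gamma(r):=\limsup_{N\to\infty}\frac1{N^2}\E\sum_x\Gamma(\langle\nabla\sigma\rangle_{x,r}).
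$$
Only sites within distance $r+1$ of the cylinder contribute to these sums. By {\bf F1} we have $\beta(r)\le Cr$.

The first lemma says that flatness at one scale controls the tilt at a larger scale.

\begin{lemma}\label{lem:tilt}
Let $r$ be large and $1\le\rho\le r$. Set $K:=r/\rho$ and $m:=(\beta(\rho)+K^4\log r)/r$.
\begin{itemize}
\item[(a)] We have $\gamma(r)\le Cm$.
\item[(b)] If $\rho=r$ and $m\le c$, there is a family with $D(u)\le Cm$ and $\E|\phi(0)|\le Crm$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition $[-r,r]\cap\Z$ into intervals of between $\rho$ and $2\rho+1$ integers, using a single interval if $\rho=r$. Taking products divides $B_r$ into at most $27K^3$ boxes. Let $\mathcal V$ be the set of configurations on $B_r$ that are flat on each box. Then $\log|\mathcal V|\le CK^3\log r$, and each $V\in\mathcal V$ has at most $CKr^2$ cut edges. For $V\in\mathcal V$ define
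$$
Y(V):=\min_{\sigma':B_r\to\{0,1\}}\Big\{\langle\omega\cdot|\nabla\sigma'|\rangle_{0,r}+2C_0r^{-4}|\sigma'-V|_{B_r}\Big\},\qquad\ex(V):=\E[Y(V)]-\tau_0\langle\nabla_3V\rangle_{0,r}.
$$
Let $\sigma_V$ be a minimizer, chosen by a fixed rule. By~\eqref{eq:kernel}, every flow satisfies $Y(V)\ge\langle f\cdot\nabla V\rangle_{0,r}+C_0r^{-4}|\sigma_V-V|_{B_r}$. Taking expectations and maximizing over the means in $P$, we obtain
\begin{equation}\label{eq:annealed}
\ex(V)\ge\Gamma(\langle\nabla V\rangle_{0,r})+C_0r^{-4}\,\E|\sigma_V-V|_{B_r}.
\end{equation}

\emph{Concentration.} The choice $\sigma'=V$ shows that $Y(V)\le CK/r$. Now $Y(V)$ is a minimum of affine functions of $\omega$, and the gradient of the active one has squared norm at most $r^{-3}Y(V)/\omega_-$. So $Y(V)$ is Lipschitz with constant $C\sqrt Kr^{-2}$. Let $t:=K^2r^{-2}\log r$. Call a site $x$ {\bf bad} if, for the capacities translated by $x$, we have $Y(V)<\E[Y(V)]-t$ for some $V\in\mathcal V$. By~\eqref{eq:conc} and a union bound, this has probability at most $r^{-100}$.

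\emph{Approximating the minimizer.} Fix $x$ within distance $r+1$ of the cylinder, and identify $x+B_r$ with $B_r$. Let $\Delta(x):=\min_{V\in\mathcal V}|\sigma-V|_{x+B_r}$. Each box lies in a translate of $B_\rho$, so
\begin{equation}\label{eq:Delta}
\limsup_{N\to\infty}N^{-2}\,\E\sum_x\Delta(x)\le Cr^3\beta(\rho).
\end{equation}
Call the horizontal cross-sections of the boxes {\bf plates}. If $\sigma$ has average at least $1/3$ on every plate, let $V_x\equiv1$. Otherwise, if it has average at most $2/3$ on every plate, let $V_x\equiv0$. In the remaining case we write $x\in\mathcal N$, and let $V_x$ attain $\Delta(x)$. Elements of $\mathcal V$ are constant on plates, so $|\sigma-V_x|_{x+B_r}\le2\Delta(x)$ in all cases.

If $x\in\mathcal N$, then $\sigma$ has at least $c\rho^2$ cut edges in $x+B_r$. This is clear if the plate averages vary by at least $1/6$ along some vertical stack of plates. If they do not, then one stack has all averages below $1/2$ and another has all averages above $1/2$. Both values then occupy at least $\rho^2r$ sites, and {\bf F1} applies. Summing over $x$, we get for $N\ge r$ that
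\begin{equation}\label{eq:count}
|\mathcal N|\le Cr^3N^2/\rho^2.
\end{equation}

To count the bad sites of $\mathcal N$, tile $\Z^3$ by cubes of side $r$, and mark a cube if it contains a bad site. A cube is marked with probability at most $r^{-97}$, and the cubes split into a bounded number of classes within which the marks are independent. By {\bf F2}, and since $\sigma$ is flat off the cylinder, $\mathcal N$ is covered by a connected set of at most $CN^2$ cubes that contains a fixed cube. Applying {\bf F3} to each class gives
\begin{equation}\label{eq:bad}
\E\,|\{x\in\mathcal N:x\text{ is bad}\}|\le Cr^3r^{-97/3}N^2\le CN^2/r.
\end{equation}

\emph{Summing the local energies.} We claim that
\begin{equation}\label{eq:local}
\ex(V_x)\le\big\langle\omega\cdot|\nabla\sigma|-\tau_0\nabla_3\sigma\big\rangle_{x,r}+Cr^{-4}\Delta(x)+\one\{x\in\mathcal N\}\big(t+C\one\{x\text{ is bad}\}\big).
\end{equation}
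Indeed, $\sigma$ is a competitor in the definition of $Y(V_x)$, and by~\eqref{eq:kernel} the averaged gradients of $\sigma$ and $V_x$ differ by at most $Cr^{-4}\Delta(x)$. It remains to compare $Y(V_x)$ with the mean of $Y(V)$ evaluated at $V=V_x$. Both vanish if $V_x$ is constant. The mean exceeds $Y(V_x)$ by at most $t$ if $x$ is not bad, and by at most $C$ in any case.

Sum~\eqref{eq:local} over the sites within distance $r+1$ of the cylinder. As $\nabla_3\sigma$ sums to one in each column, the first term on the right sums to $M_N(\be_3)-\tau_0N^2+O(Nr)$. Its mean is $o(N^2)$ by~\eqref{eq:tau}. Using~\eqref{eq:Delta}--\eqref{eq:bad} for the other terms, we conclude that
\begin{equation}\label{eq:sum}
\limsup_{N\to\infty}N^{-2}\,\E\sum_x\ex(V_x)\le Cm.
\end{equation}
By~\eqref{eq:annealed} and~\eqref{eq:kernel} we have $\Gamma(\langle\nabla\sigma\rangle_{x,r})\le\ex(V_x)+Cr^{-4}\Delta(x)$. This proves (a).

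For (b), each $V_x$ is flat. By~\eqref{eq:kernel} and~\eqref{eq:Delta}, the mean of $\sum_x\langle\nabla_3V_x\rangle$ is at least $(1-Cm)N^2\ge N^2/2$ for large $N$. Together with~\eqref{eq:sum}, this gives a deterministic flat $V$ with $h:=\langle\nabla_3V\rangle_{0,r}>0$ and $\ex(V)\le Cmh$. Let $V^x$ be the translate of $V$ to $x+B_r$, and let $\sigma^x$ be the corresponding minimizer there. Define a stationary field by
$$
\phi(y):=\frac1h\sum_x\chi_r(y-x)(\sigma^x-V^x)(y).
$$
Since $\sum_x\chi_r(y-x)\nabla V^x(y)=h\be_3$, the function $u=y_3+\phi$ satisfies
$$
\nabla_iu(y)=\frac1h\sum_x\Big[\chi_r(y-x)\nabla_i\sigma^x(y)+\nabla_i\chi_r(y-x)\,(\sigma^x-V^x)(y+\be_i)\Big].
$$
Hence $\E[\omega\cdot|\nabla u|(0)]\le\E[Y(V)]/h$, which means that $D(u)\le\ex(V)/h\le Cm$. Finally,~\eqref{eq:annealed} gives $\E|\phi(0)|\le h^{-1}r^{-3}\E|\sigma_V-V|_{B_r}\le Crm$.
\end{proof}

The second lemma says that small tilt lets flatness pass to a larger scale.

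\begin{lemma}\label{lem:flat}
For $1\le r\le R$ we have $\beta(R)\le C\beta(3r)+C(R/r)^4\,r\gamma(r)$.
\end{lemma}

\begin{proof}
Let $\bar\sigma:=\chi_r*\chi_r*\sigma$. Fix $x$, and set
$$
Q:=x+B_{R+r}\quad\text{and}\quad g(x):=\sum_{z\in x+B_{R+2r}}\Gamma(\langle\nabla\sigma\rangle_{z,r}).
$$
By convexity, $\Gamma(\nabla\bar\sigma)\le r^{-3}g(x)$ on $Q$. Following a lattice path with no downward steps, we get
$$
\bar\sigma(z)\le\bar\sigma(z')+\eta\quad\text{for }z,z'\in Q\text{ with }z_3\le z_3',\qquad\text{where }\eta:=CRr^{-3}g(x).
$$
Let $k$ be the greatest height of a site of $Q$ at which $\bar\sigma\le1/2$, with $k=-\infty$ if there is none. In $Q$ we then have $\bar\sigma>1/2$ above height $k$, and $\bar\sigma\le1/2+\eta$ at or below height $k$. Let $V:=\one\{z_3>k\}$.

Take $y\in x+B_R$, and let $V'=\one\{z_3>k'\}$ attain $\delta:=\delta_{3r}(y)$. On $y+B_r$, the function $\bar\sigma$ is within $\delta r^{-3}$ of $\bar V':=\chi_r*\chi_r*V'$. The vertical marginal of $\chi_r*\chi_r$ is symmetric, and gives mass at least $c/r$ to each integer in $[-r/2,r/2]$. So for $j\ge1$,
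$$
\bar V'\ge\tfrac12+c\min(j/r,1)\ \text{ at heights}\ge k'+j,\qquad\bar V'\le\tfrac12-c\min(j/r,1)\ \text{ at heights}\le k'+1-j.
$$
Suppose that $V$ and $V'$ differ on $j\ge1$ layers of $y+B_r$. If $k'<k$, we compare $\bar\sigma$ with $\bar V'$ on the highest of these layers, and if $k'>k$, on the lowest. In both cases $j/r\le C(\eta+\delta r^{-3})$. Therefore
$$
|\sigma-V|_{y+B_r}\le C\delta_{3r}(y)+Cr^3\eta.
$$
Cover $x+B_R$ by at most $C(R/r)^3$ such cubes, at fixed offsets from $x$, to bound $\delta_R(x)$. Summing over $x$ and dividing by $N^2R^3$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
By Lemmas~\ref{lem:tilt}(a) and~\ref{lem:flat}, for $\rho\le r\le R$ and $r$ large,
\begin{equation}\label{eq:recursion}
\beta(R)\le C\beta(3r)+C(R/r)^4\big(\beta(\rho)+(r/\rho)^4\log r\big).
\end{equation}
We show by induction that $\beta(R)\le A\exp((\log R)^{3/4})$ for some $A\ge1$. Put $\ell:=\log R$, and choose $r:=\lfloor R\exp(-\ell^{0.3})\rfloor$ and $\rho:=\lfloor R\exp(-\ell^{0.7})\rfloor$. We have $(\ell-t)^{3/4}\le\ell^{3/4}-\frac34t\ell^{-1/4}$ for $0\le t\le\ell$. For large $\ell$, the induction hypothesis therefore bounds the right-hand side of~\eqref{eq:recursion} by
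$$
CA\,e^{\ell^{3/4}}\Big(e^{-c\ell^{0.05}}+e^{4\ell^{0.3}-c\ell^{0.45}}\Big)+C\ell\,e^{4\ell^{0.3}+4\ell^{0.7}}.
$$
This is at most $Ae^{\ell^{3/4}}$ once $\ell$ exceeds a constant that does not depend on $A$. The remaining values of $R$ are covered by $\beta(R)\le CR$, if $A$ is large.

Now apply Lemma~\ref{lem:tilt}(b) with $r=\rho=\lceil e^{2n}\rceil$, and note that $2^{3/4}<2$.
\end{proof}

\subsection{A thin slab has little influence on the height}

For integers $a<b$, let $\Fc_{a,b}$ be the sigma algebra generated by the capacities $\omega_i(x)$ with $a\le x_1<b$. Given a family $u$, let $(\omega',u')$ be a {\bf replica over} $[a,b)$: the pairs $(\omega,u)$ and $(\omega',u')$ are conditionally independent and identically distributed given $\Fc_{a,b}$. They have the same capacities in the slab, and their joint law is invariant under transversal translations. Set $\psi:=u'-u$. The next lemma says that the size of $\psi$ is carried across the slab.

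\begin{lemma}\label{lem:transport}
Assume~\eqref{eq:assumption}. There is a function $\eps(T)$, tending to zero as $T\to\infty$, such that for every family with $D:=D(u)\le1$ and all $a\le j\le k\le b$,
$$
\Big|\E\,e^{-|\psi(k\be_1)|/T}-\E\,e^{-|\psi(j\be_1)|/T}\Big|\le C\Big(\frac{(b-a)D}T+\eps(T)\Big).
$$
\end{lemma}

\begin{proof}
Let $f^\pm$ be flows with means $\tau_0\be_3\pm s\be_1$. As $D\le1$, we have $\E|\nabla\psi|\le C$ at every site. Let $\eps(T)$ be a function for which Lemma~\ref{lem:average} holds for both flows, with this gradient bound. Write $L:=b-a$, and let $\sum'$ denote the sum over the edges $(l\be_1,i)$ with $j\le l<k$ and $i=1,2,3$.

Let $h$ be a bounded divergence-free field and $w$ a bounded function, jointly stationary under transversal translations. Summation by parts in the transversal directions leaves a telescoping sum, and gives
\begin{equation}\label{eq:flux}
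{\sum}'\,\E[h_e\nabla_ew]=\E\big[h_1((k-1)\be_1)\,w(k\be_1)\big]-\E\big[h_1((j-1)\be_1)\,w(j\be_1)\big].
\end{equation}

Define $G(t):=\int_0^te^{-|v|/T}dv$, so that $|G|\le T$, and let $\theta_e:=\nabla_eG(\psi)/\nabla_e\psi\in[0,1]$, with $0/0:=0$. Let $f$ be one of $f^\pm$, and put $f':=f(\omega')$. On the edges of the slab the two sets of capacities agree, so
$$
(f_e'-f_e)\nabla_e\psi=d_e(u',f)+d_e(u,f')-d_e(u,f)-d_e(u',f').
$$
All four deficits are non-negative. Multiplying by $\theta_e$ gives
$$
\theta_ed_e(u',f)\le(f_e'-f_e)\nabla_eG(\psi)+d_e(u,f)+d_e(u',f').
$$
We sum this using~\eqref{eq:deficit} and~\eqref{eq:flux}. Since $f$ and $f'$ have the same mean, Lemma~\ref{lem:average} bounds the boundary terms, and
\begin{equation}\label{eq:caccioppoli}
{\sum}'\,\E[\theta_ed_e(u',f^\pm)]\le2LD+4\eps(T)T.
\end{equation}

Next let $g:=f^+-f^-$ and $w:=Te^{-|\psi|/T}$. We have $g_e\nabla_eu=d_e(u,f^-)-d_e(u,f^+)$, and likewise for $u'$. Also $|\nabla_ew|\le\theta_e|\nabla_e\psi|$. Hence
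$$
|g_e\nabla_ew|\le\sum_\pm\big(d_e(u,f^\pm)+\theta_ed_e(u',f^\pm)\big).
$$
By~\eqref{eq:deficit} and~\eqref{eq:caccioppoli}, the left-hand side of~\eqref{eq:flux} with $h=g$ is at most $6LD+8\eps(T)T$ in absolute value. By Lemma~\ref{lem:average}, its right-hand side is within $4\eps(T)T$ of $2s\,(\E[w(k\be_1)]-\E[w(j\be_1)])$. Dividing by $2sT$ completes the proof.
\end{proof}

We now use the independence of disjoint slabs.

\begin{lemma}\label{lem:influence}
Assume~\eqref{eq:assumption}, and let $\eta>0$. There are $c_0>0$ and $T_1<\infty$ with the following property. Let $u$ be a family with $D(u)\le1$, let $T\ge T_1$, and suppose that $(b-a)D(u)\le c_0T$. If $\vartheta:\R\to[0,1]$ is $4/T$-Lipschitz and vanishes outside $[-2T,2T]$, then
$$
\operatorname{Var}\big(\E[\vartheta(\phi(x))\mid\Fc_{a,b}]\big)\le\eta\quad\text{whenever }a\le x_1\le b.
$$
\end{lemma}

\begin{proof}
For $t\in\R$ define $\Phi_t\in L^2(\R)$ by $\Phi_t(v):=\sqrt{2/T}\,e^{-(v-t)/T}\one\{v>t\}$. The inner product of $\Phi_t$ and $\Phi_{t'}$ is $e^{-|t-t'|/T}$. Hence, with $\psi$ defined by a replica over $[a,b)$,
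$$
I(j;a,b):=\E\big\|\E[\Phi_{\phi(j\be_1)}\mid\Fc_{a,b}]-\E[\Phi_{\phi(0)}]\big\|^2=\E\,e^{-|\psi(j\be_1)|/T}-\big\|\E[\Phi_{\phi(0)}]\big\|^2.
$$
Let $I(L):=\max_{0\le j\le L}I(j;0,L)$, which is at most one. By Lemma~\ref{lem:transport}, every term in this maximum is within $\eta_L:=C(LD(u)/T+\eps(T))$ of $I(L)$.

The sigma algebras $\Fc_{0,L}$ and $\Fc_{L,2L}$ are independent, so the projections of a centred variable onto them are orthogonal. Using stationarity as well, we obtain
$$
I(2L)\ge I(L;0,2L)\ge I(L;0,L)+I(L;L,2L)\ge2I(L)-2\eta_L.
$$
Iterating $k$ times gives $I(L)\le2^{-k}+C(kLD(u)/T+\eps(T))$. This is as small as we wish if we first take $k$ large, and then $c_0$ small and $T_1$ large.

Finally, $\vartheta(t)$ is the inner product of $\Phi_t$ with $\sqrt{T/2}\,(\vartheta/T-\vartheta')$, a function of norm at most $C$. The variance in the lemma is therefore at most $CI(b-a)$.
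\end{proof}

\subsection{Flattening a family}

The next proposition halves the typical height. The parameter $S$ determines how far into the tail the operation reaches, and the excess grows in proportion to it.

\begin{prop}\label{prop:halve}
Assume~\eqref{eq:assumption}. There are constants $T_*\ge2$ and $C_1\ge5$ with the following property. Let $0<\hat D\le1$ and $S\ge T\ge T_*$, and let $u=x_3+\phi$ be a family with $D(u)\le\hat D$ and $\P(|\phi(0)|\le T)\ge0.95$. Then there is a family $\tilde u=x_3+\tilde\phi$ such that
$$
D(\tilde u)\le C_1\hat DS/T,\qquad|\tilde\phi|\le|\phi|+4S,\qquad\P(|\tilde\phi(0)|\le T/2)\ge\P(|\phi(0)|\le S)-0.01.
$$
\end{prop}

\begin{proof}
Take $c_0$ and $T_1$ from Lemma~\ref{lem:influence} with $\eta=10^{-6}$. Let $T_*:=\max(2,T_1,2/c_0)$ and $L:=\lfloor c_0T/\hat D\rfloor$, so that $L\ge c_0T/(2\hat D)$. Partition $\Z$ into intervals $[a,a+L)$, with an independent and uniformly distributed offset. We condition on the offset in the computations below.

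For $\kappa\in(0,1)$ and $x_1\in[a,a+L)$, let $q_\kappa(x)$ be the $\kappa$-quantile of the conditional law of $\phi(x)$ given $\Fc_{a,a+L}$. Let $[t]:=\max(-3S,\min(t,3S))$, and define
$$
\phi_\kappa:=\phi+[q_\kappa-\phi]\quad\text{and}\quad u_\kappa:=x_3+\phi_\kappa.
$$
Because of the random offset, each $u_\kappa$ is a family.

\emph{The excess.} Let $e$ be an edge with both endpoints in one slab, and let $u'$ be a replica over that slab. Put $v:=u+[u'-u]$ and $v':=u'+[u-u']$. For some $\theta\in[0,1]$ we have $\nabla_ev=(1-\theta)\nabla_eu+\theta\nabla_eu'$ and $\nabla_ev'=\theta\nabla_eu+(1-\theta)\nabla_eu'$. Hence
$$
|\nabla_ev|+|\nabla_ev'|\le|\nabla_eu|+|\nabla_eu'|.
$$
Exchanging the replicas exchanges $v$ and $v'$, and preserves $\omega_e$. It follows that $\E[\omega_e|\nabla_ev|]\le\E[\omega_e|\nabla_eu|]$.

Given $(\omega,u)$, the number $u_\kappa(x)$ is the $\kappa$-quantile of $v(x)$, because quantiles commute with continuous non-decreasing maps. Among all couplings of two real variables, the quantile coupling minimizes the mean distance. Thus
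$$
\int_0^1\E[\omega_e|\nabla_eu_\kappa|]\,d\kappa\le\E[\omega_e|\nabla_ev|]\le\E[\omega_e|\nabla_eu|].
$$
On an edge that joins two slabs we use $|\nabla_eu_\kappa|\le|\nabla_eu|+6S$. Averaging over the offset gives
\begin{equation}\label{eq:average}
\int_0^1D(u_\kappa)\,d\kappa\le D(u)+6\omega_+S/L\le C\hat DS/T.
\end{equation}

\emph{The height.} Divide $[-T,T]$ into eight equal intervals, and let $[t_0,t_0+T/4]$ be one that is most likely to contain $\phi(0)$. Then the probabilities
$$
\alpha_1:=\P(-T\le\phi(0)\le t_0+T/4)\quad\text{and}\quad\alpha_2:=\P(t_0\le\phi(0)\le T)
$$
satisfy $\alpha_1+\alpha_2\ge\frac98\cdot0.95>1.06$. Let $\vartheta_1$ and $\vartheta_2$ equal one on the two intervals in this display, and decrease linearly to zero over a distance $T/4$. By Lemma~\ref{lem:influence} and Chebyshev's inequality, with probability at least $0.99$ the conditional means of $\vartheta_1(\phi(0))$ and $\vartheta_2(\phi(0))$ are at least $\alpha_1-0.02$ and $\alpha_2-0.02$. On this event,
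\begin{equation}\label{eq:quantile}
t_0-T/4\le q_\kappa(0)\le t_0+T/2\quad\text{for all }\kappa\in(1.02-\alpha_2,\ \alpha_1-0.02).
\end{equation}

This interval of values of $\kappa$ has length at least $0.02$. Since the excess is never negative,~\eqref{eq:average} shows that the interval contains a deterministic $\kappa$ with $D(u_\kappa)\le C\hat DS/T$. Set $\tilde\phi:=\phi_\kappa-t_0-T/8$. Then $|\tilde\phi|\le|\phi|+4S$. If~\eqref{eq:quantile} holds and $|\phi(0)|\le S$, then $\phi_\kappa(0)=q_\kappa(0)$, and so $|\tilde\phi(0)|\le3T/8$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that the theorem fails, so that~\eqref{eq:assumption} holds. For a family $u$ and $j=0,\ldots,4$, let
$$
h_j(u):=\log\min\big\{t\ge1:\P(|\phi(0)|\le t)\ge0.95+0.01j\big\}.
$$
Then $0\le h_0\le\cdots\le h_4$. Let $C_1$ be as in Proposition~\ref{prop:halve}, and fix $\theta\in(0,1/2)$ with $2\theta\log C_1\le0.1$. For large $n$ put $\lambda_j:=\theta^jn^{1/5}$, and define the potential
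$$
\Psi_n(u):=\log\big(D(u)+e^{-n}\big)+\sum_{j=0}^4\lambda_jh_j(u).
$$
We always have $\Psi_n\ge-n$. By Markov's inequality, the family from Proposition~\ref{prop:first} has $\Psi_n\le-n+Cn^{1/5}n^{3/4}$. Choose a family $u_n$ at which $\Psi_n$ is within $1$ of its infimum, and write $h_j:=h_j(u_n)$. For large $n$ it follows that
\begin{equation}\label{eq:near}
\hat D:=D(u_n)+e^{-n}\le e^{-n/2}\quad\text{and}\quad h_4\le Cn^{3/4}.
\end{equation}

We claim that $h_0<\log T_*$ for all large $n$. Suppose not, and let $j\in\{1,2,3,4\}$. Apply Proposition~\ref{prop:halve} to $u_n$ with $T=e^{h_0}$ and $S=e^{h_j}$. The resulting family $\tilde u$ satisfies
$$
h_i(\tilde u)\le h_0-\log2\ \text{ for }i<j,\qquad h_i(\tilde u)\le h_i+\log C_1\ \text{ for }i\ge j,
$$
and $D(\tilde u)+e^{-n}\le2C_1\hat De^{h_j-h_0}$. By the choice of $u_n$,
$$
-1\le\Psi_n(\tilde u)-\Psi_n(u_n)\le\log(2C_1)+(h_j-h_0)-\lambda_{j-1}(h_{j-1}-h_0+\log2)+2\lambda_j\log C_1.
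$$
Since $2\lambda_j\log C_1\le0.1\lambda_{j-1}$ and $\lambda_{j-1}\to\infty$, we conclude for large $n$ that
$$
h_j-h_0\ge\lambda_{j-1}\big(h_{j-1}-h_0+\tfrac12\big).
$$
Combining the four inequalities gives $h_4\ge\frac12\lambda_0\lambda_1\lambda_2\lambda_3=\frac12\theta^6n^{4/5}$. This contradicts~\eqref{eq:near} for large $n$, and the claim follows.

The families $u_n=x_3+\phi_n$ thus satisfy $D(u_n)\to0$ and $\P(|\phi_n(0)|\le T_*)\ge0.95$. By Lemma~\ref{lem:limit}, there is a shift-invariant measure on non-crossing minimal surfaces. This contradicts Theorem~\ref{thm:non-crossing}. Hence $\tau$ is differentiable at $\be_3$, and by symmetry its gradient there is $\tau_0\be_3$.\qed

\begin{thebibliography}{99}

\bibitem{AHH} D.~Ahlberg, J.~Hanson and C.~Hoffman. The number of geodesics in planar first-passage percolation grows sublinearly. arXiv:2208.11576.

\bibitem{AH} D.~Ahlberg and C.~Hoffman. Random coalescing geodesics in first-passage percolation. arXiv:1609.02447.

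\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).

\bibitem{Ale} K.~S.~Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{BGP} M.~Bassan, S.~Gilboa and R.~Peled. Non-constant ground configurations in the disordered ferromagnet. arXiv:2309.06437.

\bibitem{BK} A.~Bovier and C.~K\"ulske. There are no nice interfaces in $(2+1)$-dimensional SOS models in random media. \emph{J. Stat. Phys.} 83 (1996).

\bibitem{BEF} J.~Bricmont, A.~El Mellouki and J.~Fr\"ohlich. Random surfaces in statistical mechanics: roughening, rounding, wetting,\,\ldots\ \emph{J. Stat. Phys.} 42 (1986).

\bibitem{CGN} A.~Chambolle, M.~Goldman and M.~Novaga. Plane-like minimizers and differentiability of the stable norm. \emph{J. Geom. Anal.} 24 (2014).

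\bibitem{DH} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. On the influence of edges in first-passage percolation on $\Z^d$. arXiv:2307.01162.

\bibitem{DG} B.~Dembin and C.~Garban. Superconcentration for minimal surfaces in first passage percolation and disordered Ising ferromagnets. arXiv:2301.11248.

\bibitem{Dob} R.~L.~Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).

\bibitem{Giu} E.~Giusti. \emph{Minimal surfaces and functions of bounded variation}. Birkh\"auser, 1984.

\bibitem{HH} D.~A.~Huse and C.~L.~Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54 (1985).

\bibitem{IM} Y.~Imry and S.-K.~Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35 (1975).

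\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem{Kes} H.~Kesten. Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation. \emph{Illinois J. Math.} 31 (1987).

\bibitem{Mar} J.~B.~Martin. Linear growth for greedy lattice animals. \emph{Stochastic Process. Appl.} 98 (2002).

\bibitem{MS} S.~Miracle-Sol\'e. Surface tension, step free energy, and facets in the equilibrium crystal. \emph{J. Stat. Phys.} 79 (1995).

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.

\bibitem{RT} R.~Rossignol and M.~Th\'eret. Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).

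\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem{Wou} M.~Wouts. Surface tension in the dilute Ising model. The Wulff construction. \emph{Comm. Math. Phys.} 289 (2009).

\end{thebibliography}

\end{document}
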